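\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\bE}{\mathbf E}
\newcommand{\sE}{\mathsf E}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Hh}{\mathcal H}
\newcommand{\eee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Locality of the extinction rate]{Metastability for the contact process on sparse graphs: locality of the extinction rate}
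\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the extinction time $\tau$ of the contact process on sparse graphs with $N$ vertices that converge locally as $N\to\infty$. Suppose that the graphs are connected, that their degrees have a bounded moment of some order $p>1$, and that the infection rate $\lambda$ exceeds the critical value $\lambda_c$ of the process on $\ZZ$. We prove that $N^{-1}\log\tau$ converges to a positive constant which depends only on the local limit, and we give a variational formula for it. This applies in particular to random planar quadrangulations and to Delaunay triangulations. Locality fails for every $\lambda<\lambda_c$, but on expanders the formula holds for all $\lambda>0$. The proof rests on a Dirichlet principle for the non-reversible dynamics, on test functions obtained by averaging over the graph, and on a symmetrisation inequality.
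\end{abstract}

\maketitle

\section{Introduction and main results}

The contact process is the standard model of an infection on a graph. Infected vertices recover at rate $1$ and infect each neighbour at rate $\lambda$; see Liggett~\cite{Lig}. On a graph with $N$ vertices the infection disappears at a finite time $\tau$, but for large $\lambda$ it first spends a very long time in a metastable state. We call the limit of $N^{-1}\log\tau$, when it exists, the \emph{extinction rate}.

The existence of this rate was proved by Durrett and Schonmann~\cite{DS} for intervals, by Mountford~\cite{Mou} for boxes of $\ZZ^d$, and by Cranston, Mountford, Mourrat and Valesin~\cite{CMMV} for truncated regular trees. The work closest to ours is that of Schapira and Valesin~\cite{SV2}. For $\lambda$ above the critical value $\lambda_c$ of the process on $\ZZ$, they treat several percolation models in boxes, as well as truncated Galton--Watson trees. Their argument requires the graph to split into smaller copies of itself. Random planar maps and Delaunay triangulations are among the cases that they leave open.

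For general connected graphs and $\lambda>\lambda_c$ there are lower bounds on $\log\EE[\tau]$. Mountford, Mourrat, Valesin and Yao~\cite{MMVY} obtain $cN$ for bounded degrees, and Schapira and Valesin~\cite{SV1} obtain $cN/(\log N)^{1+\eps}$ for arbitrary degrees. A general exponential upper bound on $\tau$ is given by Komj\'athy, Seiler and Valesin~\cite{KSV}. On random regular graphs and configuration models, the threshold for exponentially long survival is the survival threshold of the local limit; see Mourrat and Valesin~\cite{MV}, Lalley and Su~\cite{LS}, Nam, Nguyen and Sly~\cite{NNS}, and Jahnel, L\"uchtrath and M\"onch~\cite{JLM}.

Here we ask whether the local limit determines the \emph{value} of the rate. The analogous question for the percolation threshold of expanders was studied by Benjamini, Nachmias and Peres~\cite{BNP}. The extinction rate is a large deviation quantity, observed on a time scale on which the infection crosses the graph many times, so local convergence gives no direct information about it. We show that it is nevertheless local on connected sparse graphs for $\lambda>\lambda_c$, with no assumption of self-similarity, amenability or expansion. The value $\lambda_c$ cannot be lowered. On expanders we prove locality for every $\lambda$.

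Our strategy has parallels with the work of Bovier, Marello and Pulvirenti~\cite{BMP} on the dilute Curie--Weiss model. They express the metastable time through a quantity that satisfies variational principles. They evaluate these principles on the random graph with test objects from the model in which \emph{the disorder has been averaged out}. The remaining hitting probabilities are controlled by a super-harmonic function, the exponential of a fraction of the free energy. Our setting differs in two ways. The contact process is not reversible, so we first have to find a Dirichlet principle for it. Moreover, a sparse graph is not close to its mean-field average, so we average only the part of the graph that lies beyond a fixed distance.

We use several ideas from the literature. Our Dirichlet principle is related to the control representations of Budhiraja, Dupuis and Maroulas~\cite{BDM}, and to the formula of Hazan and Jaakkola~\cite{HJ} for a partition function in terms of successive randomly perturbed optimisations. Ordinary maximum flows were shown to be local by Cs\'oka~\cite{Cs}. Lemma~\ref{lem:sub} belongs to the family of correlation inequalities of van den Berg, H\"aggstr\"om and Kahn~\cite{BHK}. The passage from submodularity to convexity, which underlies Proposition~\ref{prop:flat}, is classical; see Lov\'asz~\cite{Lov} and Murota~\cite{Mur}.

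\subsection{The contact process on a sequence of graphs}

Let $G$ be a simple graph with vertex set $V$, $|V|=N$, and degrees $d_v$. We use the graphical construction on the time axis $\RR$. Each vertex carries \emph{recovery marks} at rate $1$, and each oriented edge carries \emph{arrows} at rate $\lambda>0$. We write $(x,s)\to(y,t)$ if there is a path from $(x,s)$ to $(y,t)$ that moves forward in time or along arrows and meets no recovery mark. The process started from $A\subset V$ is $\xi^A_t=\{y: A\times\{0\}\to(y,t)\}$. We denote its law by $\PP_A$ and the hitting time of $\emptyset$ by $\tau$. Its generator is
\[
\Ll h(A)=\sum_{v\in A}\big[h(A\setminus\{v\})-h(A)\big]+\lambda\sum_{v\notin A}n_v(A)\big[h(A\cup\{v\})-h(A)\big],
\]
where $n_v(A)$ is the number of neighbours of $v$ in $A$.

The law of the construction is unchanged if time and all arrows are reversed (\emph{duality}). Events that are preserved by deleting arrows and adding recovery marks are positively correlated (\emph{Harris' inequality}). Set
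\[
F_t=-\log\PP_V(\tau\le t),\qquad K_v=\log\big(2(1+\lambda d_v)\big),\qquad K(A)=\sum_{v\in A}K_v .
\]
The process started from $\{v\}$ dies by time $1$ with probability at least $(1-\eee^{-1})/(1+\lambda d_v)$. Hence Harris' inequality gives
\begin{equation}\label{eq:kill}
\PP_A(\tau\le1)\ge\eee^{-K(A)}.
\end{equation}
Our graphs have bounded average degree, so $\sum_v\eee^{K_v}\le C_0N$ for a constant $C_0$. Since $K_v$ and $K_v^2$ are at most $\eee^{K_v}$,
\begin{equation}\label{eq:K}
F_t\le K(V)\le C_0N\quad(t\ge1),\qquad K(A)^2\le C_0N|A|.
\end{equation}

For $R\ge1$, let $B_R(v)$ be the subgraph induced by the vertices within distance $R$ of $v$. It is rooted at $v$, and each of its vertices is labelled with its degree in $G$. We consider graphs $G_N$ with $N$ vertices, where $N\to\infty$ along some sequence, and the following conditions.
\begin{itemize}
\item[(L)] There is a random rooted graph $(G_\infty,o)$, with expectation $\sE$, such that for every $R$ the empirical distribution of the isomorphism types of the balls $B_R(v)$ converges to the law of $B_R(o)$. Moreover, $N^{-1}\sum_vd_v\to\sE[d_o]<\infty$.
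\item[(C)] $G_N$ is connected and $\sum_vd_v^p\le MN$, for fixed $p>1$ and $M<\infty$.
\item[(E)] For every $\delta>0$ there is $R$ such that, for large $N$, any two sets of at least $\delta N$ vertices are at distance at most $R$.
\end{itemize}
Condition (E) is a weak form of expansion.

\subsection{The limiting variational problem}\label{sec:limit}

On any locally finite graph we introduce independent Poisson processes of points $(t,w)$, where $t>0$ is a time and $w\ge0$ is a weight.
\begin{itemize}
\item Each vertex $v$ carries \emph{gates} with intensity $\dd t\,\rho_v(\dd w)$. Here $\rho_v$ is the measure on $[0,K_v]$ with $\rho_v([0,w])=\eee^w$.
\item Each oriented edge carries \emph{links} with intensity $\lambda\,\dd t\,\eee^{-w}\dd w$.
\end{itemize}
We write $\bE$ for the expectation over these points.

Fix $T>0$. A \emph{potential} is a family $f=(f_v)$ of right-continuous step functions $f_v:[0,T]\to[0,1]$, depending measurably on the points, with the following properties. We have $f_v(0)=1$, and $f_v(t)$ depends only on the points with time at most $t$. The function $f_v$ jumps down only at gates at $v$, and jumps up only at links into $v$. The \emph{energy} of $f$ at $v$ is
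\begin{equation}\label{eq:energy}
\Dd_v(f)=K_vf_v(T)+\sum_{\substack{\text{gates }(t,w)\\ \text{at }v}}w\,[f_v(t-)-f_v(t)]
+\sum_{y\sim v}\ \sum_{\substack{\text{links }(t,w)\\ \text{from $v$ to $y$}}}w\,[f_v(t)-f_y(t)]_+ ,
\end{equation}
where only times $t\le T$ are counted. On a finite graph we set $\Dd=\sum_v\Dd_v$.

A \emph{rule of range $R$} assigns a step function $g(B,\omega)$ to each labelled ball $B$ of radius $R$ and each configuration $\omega$ of gates and links on $B$. We require that $g$ be invariant under isomorphisms and have, at the root of $B$, the properties listed above. Applying a rule to every ball $B_R(v)$ yields a potential $g=(g_v)$ on any graph. A rule is \emph{bounded} if, for some $\Delta$, it is identically $1$ on all balls that carry a label larger than $\Delta$. We define
\begin{equation}\label{eq:gamma}
\gamma_T=\inf_{g}\ \sE\,\bE\,[\Dd_o(g)],\qquad \gamma=\inf_{T>0}\gamma_T,
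\end{equation}
where $g$ runs over the bounded rules of all ranges. The number $\gamma$ depends only on $\lambda$ and on the law of $(G_\infty,o)$. The rule $g\equiv1$ shows that it is finite.

\subsection{Main results}

We say that $(G_N)$ \emph{has extinction rate $\gamma$} if, for the process started from $V$,
\[
\frac1N\log\EE_V[\tau]\to\gamma\qquad\text{and}\qquad\frac1N\log\tau\to\gamma\quad\text{in probability}.
\]

\begin{theorem}[Locality on connected graphs]\label{thm:conn}
Let $\lambda>\lambda_c$ and assume \textup{(L)} and \textup{(C)}. Then $(G_N)$ has the extinction rate $\gamma$ given by \eqref{eq:gamma}, and $\gamma>0$.
\end{theorem}

The threshold in this theorem is sharp.

\begin{proposition}\label{prop:fail}
For every $\lambda\in(0,\lambda_c)$ there are numbers $a<a'$ and two sequences of connected graphs of bounded degree, with the same local limit, such that with probability tending to one $\tau\le\eee^{aN}$ on the first and $\tau\ge\eee^{a'N}$ on the second.
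\end{proposition}

Expansion restores locality for all infection rates.

\begin{theorem}[Locality on expanders]\label{thm:exp}
Let $\lambda>0$ and assume \textup{(L)} and \textup{(E)}. Then $(G_N)$ has the extinction rate $\gamma\ge0$ given by \eqref{eq:gamma}.
\end{theorem}

For example, when $\lambda>\lambda_c$ all sequences of connected $d$-regular graphs with diverging girth have one and the same rate. For those that are expanders, this holds at every $\lambda$. The next statement lists some random graphs. Here $\EE_V[\tau]$ is the mean given the graph, and both limits hold in probability.

\begin{corollary}\label{cor:ex}
The following graphs have a deterministic extinction rate, given by \eqref{eq:gamma}.
\begin{itemize}
\item[(a)] For $\lambda>\lambda_c$, the simple graph underlying a uniform rooted planar quadrangulation with $n$ faces.
\item[(b)] For $\lambda>\lambda_c$, the Poisson--Delaunay triangulation of the plane, restricted to the points whose Voronoi cells meet $[-n,n]^2$.
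\item[(c)] For $\lambda>0$, the preferential attachment graph of \cite{ABS} with at least two edges per new vertex.
\end{itemize}
In \textup{(a)} and \textup{(b)} the rate is positive.
\end{corollary}

We do not know whether Theorem~\ref{thm:conn} has an analogue at $\lambda=\lambda_c$, or whether the rates in (a) and (b) exist for $\lambda\le\lambda_c$.

\subsection{Proof of the main theorems}

The role that the capacity plays in \cite{BMP} is taken here by the probability of extinction within a fixed time. It is convenient to use the softened version
\[
u_t(A)=-\log\EE_A\big[\eee^{-K(\xi_t)}\big].
\]
By \eqref{eq:kill} and the Markov property,
\begin{equation}\label{eq:sandwich}
F_{t+1}\le u_t(V)\le F_t .
\end{equation}
Our first ingredient is that $u_T(V)$ is local. This needs neither (C) nor (E).

\begin{theorem}\label{thm:fixed}
Let $\lambda>0$ and assume \textup{(L)}. Then $u_T(V)/N\to\gamma_T$ for every $T>0$.
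\end{theorem}

The other two ingredients say that slow routes to extinction are not much cheaper than fast ones.

\begin{theorem}\label{thm:longC}
Let $\lambda>\lambda_c$. There are positive constants $c,C,T_0,N_0$, depending only on $\lambda$, $p$ and $M$, such that for every graph satisfying \textup{(C)} with $N\ge N_0$, all $T\ge T_0$ and all $s\ge0$,
\begin{equation}\label{eq:longC}
\PP_V(\tau\le s)\le(1+2s)\exp\Big(-F_T+\frac{CN}{\log T}\Big).
\end{equation}
If in addition $N\ge2\lceil\log^4T\rceil^2$, then $F_T\ge cN/(\log\log T)^2$.
\end{theorem}

\begin{theorem}\label{thm:longE}
Let $\lambda>0$ and assume \textup{(L)} and \textup{(E)}. For every $\eps>0$ there is $T$ such that, for large $N$ and all $s\ge0$,
\begin{equation}\label{eq:longE}
\PP_V(\tau\le s)\le(1+2s)\exp(-F_T+\eps N).
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:conn} and~\ref{thm:exp}]
From any state, the process dies within time $T+1$ with probability at least $\eee^{-F_{T+1}}$. By \eqref{eq:sandwich} this gives
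\begin{equation}\label{eq:upper}
\EE_V[\tau]\le(T+1)\,\eee^{F_{T+1}}\le(T+1)\,\eee^{u_T(V)}.
\end{equation}
Theorem~\ref{thm:fixed} yields $\limsup N^{-1}\log\EE_V[\tau]\le\gamma$. Markov's inequality gives the same upper bound for $N^{-1}\log\tau$ in probability.

If $\gamma=0$, the lower bounds hold because $\tau$ dominates an exponential variable of mean $1$. Otherwise, let $0<\eps<\gamma/2$. Under either set of assumptions, \eqref{eq:longE} holds for some fixed $T$. Moreover, $F_T\ge u_T(V)\ge(\gamma-o(1))N$. Hence
\[
\PP_V\big(\tau\le\eee^{(\gamma-2\eps)N}\big)\le3\,\eee^{-\eps N+o(N)},
\]
which gives both lower bounds. Finally, in the setting of Theorem~\ref{thm:conn}, the two estimates of Theorem~\ref{thm:longC} imply $\gamma\ge c/(\log\log T)^2-C/\log T$. This is positive for large $T$.
\end{proof}

\subsection{Outline}

Section~\ref{sec:fixed} contains the Dirichlet principle and the construction of the averaged test functions, which together give Theorem~\ref{thm:fixed}. In Section~\ref{sec:conn} we show that a flat cut in space-time is cheaper than any other, and deduce Theorem~\ref{thm:longC} by induction over time scales. Section~\ref{sec:exp} proves Theorem~\ref{thm:longE} with a super-harmonic function. Proposition~\ref{prop:fail} and Corollary~\ref{cor:ex} are proved in Section~\ref{sec:ex}.

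\section{Fixed-time analysis via a Dirichlet principle}\label{sec:fixed}

We write $u_T(V)$ as a minimal energy. Bounded rules then serve as test functions for the upper bound in Theorem~\ref{thm:fixed}. For the lower bound we turn the minimiser into a rule by averaging.

\subsection{The Dirichlet principle}

Let $Q\subset V$ contain each $v$ with probability $1-\eee^{-K_v}$, independently of everything else, and set $\eta_t=\{v:(v,0)\to Q\times\{t\}\}$. Then
\begin{equation}\label{eq:eta}
\eee^{-u_t(A)}=\PP(\eta_t\cap A=\emptyset).
\end{equation}
Thus $u_t$ is increasing in $A$, and by Harris' inequality it is subadditive. Considering only the first jump, with $a=1+\lambda d_v$, we find
\[
\eee^{-u_t(\{v\})}\ge\eee^{-at}\eee^{-K_v}+(1-\eee^{-at})/a\ge\eee^{-K_v}.
\]
Therefore the gradient $\nabla_vu_t(A)=u_t(A\cup\{v\})-u_t(A\setminus\{v\})$ satisfies
\begin{equation}\label{eq:grad}
0\le\nabla_vu_t(A)\le K_v .
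\end{equation}
The backward equation for $\eee^{-u_t}$ reads
\begin{equation}\label{eq:HJ}
\partial_tu_t(A)=\sum_{v\in A}\big(1-\eee^{\nabla_vu_t(A)}\big)+\lambda\sum_{v\notin A}n_v(A)\big(1-\eee^{-\nabla_vu_t(A)}\big).
\end{equation}

\begin{proposition}[Dirichlet principle]\label{prop:dir}
On every finite graph, $u_T(V)=\min_f\bE[\Dd(f)]$, where the minimum is over all potentials.
\end{proposition}

\begin{proof}
If $f$ is a potential and $z\in(0,1)$, then $\one\{f>z\}$ is a potential, and $\Dd(f)=\int_0^1\Dd(\one\{f>z\})\,\dd z$. We may therefore assume that $f_v(t)=\one\{v\in S_t\}$ for a set-valued process $S_t$.

Let $Y_t$ be the sum of $u_{T-t}(S_t)$ and of all gate and link terms of $\Dd(f)$ up to time $t$. Then $Y_0=u_T(V)$ and $Y_T=\Dd(f)$. Between points, $Y$ has derivative $-(\partial u)_{T-t}(S_t)$, where $\partial u$ is given by \eqref{eq:HJ}. Write $a_v=\nabla_vu_{T-t}(S_{t-})$. The jump of $Y$ at a point $(t,w)$ is as follows.
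\begin{itemize}
\item At a gate at $v\in S_{t-}$ it equals $0$ or $w-a_v$, so it is at least $-(a_v-w)_+$.
\item At a link from a vertex of $S_{t-}$ to $v\notin S_{t-}$ it equals $w$ or $a_v$, so it is at least $w\wedge a_v$.
\item At any other point it is at least $0$.
\end{itemize}
These lower bounds are bounded predictable functions of $(t,w)$. By \eqref{eq:grad},
\[
-\int(a_v-w)_+\,\rho_v(\dd w)=1-\eee^{a_v},\qquad\int_0^\infty(w\wedge a_v)\,\eee^{-w}\dd w=1-\eee^{-a_v}.
\]
By \eqref{eq:HJ}, the compensator of the lower bounds exactly cancels the derivative of $Y$. Hence $\bE[Y_T]\ge Y_0$. Equality holds for the potential that makes the cheaper choice in the first two cases and does not move in the third.
\end{proof}

\subsection{Averaged test functions}

\begin{proposition}\label{prop:avg}
For every finite graph, every $T>0$ and every integer $R_0\ge1$, there is a rule $g$ of range $R_0$ such that
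\[
\bE[\Dd(g)]\le u_T(V)+\frac{2\lambda T}{\sqrt{R_0}}\sum_vd_v .
\]
\end{proposition}

\begin{proof}
Let $f$ be a minimiser in Proposition~\ref{prop:dir}.

\step{Step 1. Averaging.} For a labelled ball $B$ of radius $R$, let $I(B)$ be the set of pairs $(v,\iota)$, where $v\in V$ and $\iota:B\to B_R(v)$ is an isomorphism. Define
\[
g^R(B,\omega)(t)=\frac1{|I(B)|}\sum_{(v,\iota)\in I(B)}\bE\big[f_v(t)\,\big|\,\text{the points on $B_R(v)$ are }\iota\omega\big],
\]
and $g^R(B,\cdot)\equiv1$ if $I(B)$ is empty. The conditional expectation is the integral over the independent points outside the ball. All gates at $v$ and all links into $v$ lie on the ball, so the properties of a potential survive this integration. Thus $g^R$ is a rule.

Suppose that $\mu_v$ is a signed measure on $[0,T]$, with integrable total variation, that is given by one isomorphism-invariant function of $B_R(v)$ and the points on it. Grouping the vertices by the type of their ball, we obtain
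\begin{equation}\label{eq:proj}
\sum_v\bE\int f_v\,\dd\mu_v=\sum_v\bE\int g^R_v\,\dd\mu_v .
\end{equation}

\step{Step 2. The energy of $g^R$.} The left limit $f_v(t-)$ is the value of $f_v$ at the preceding gate at $v$ or link into $v$, or at time $0$ if there is none. Hence the first two terms of \eqref{eq:energy} have the form $\int f_v\,\dd\mu_v$. By \eqref{eq:proj}, their total expectation is the same for $f$ and for $g^R$.

For the link terms we use a test flow. Along a link $(t,w)$ from $x$ to $y$, send the amount $\varphi=w\,\one\{g^R_x(t)>g^R_y(t)\}$. Let $\mu_v$ be the divergence of this flow: it has mass $\varphi$ at the time of each link out of $v$, and mass $-\varphi$ at the time of each link into $v$. The link part of $\Dd(g^R)$ equals $\sum_v\int g_v^R\,\dd\mu_v$. Since $0\le\varphi\le w$, the link part of $\Dd(f)$ is at least $\sum_v\int f_v\,\dd\mu_v$.

The measure $\mu_v$ is determined by $B_{R+1}(v)$ and the points on it, so \eqref{eq:proj} applies with $R+1$ in place of $R$. Also $|\mu_v|\le\nu_v$, where $\nu_v$ has mass $w$ at the time of each link into or out of $v$. It follows that
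\begin{equation}\label{eq:eR}
\bE[\Dd(g^R)]\le u_T(V)+e_R,\qquad e_R=\sum_v\bE\int|g_v^{R+1}-g_v^R|\,\dd\nu_v .
\end{equation}

\step{Step 3. Choice of $R$.} Set
\[
W=\sum_v\bE\,\nu_v([0,T])=2\lambda T\sum_vd_v,\qquad h_R=\sum_v\bE\int(g^R_v)^2\,\dd\nu_v\in[0,W].
\]
Apply \eqref{eq:proj} to the measures $g^R_v\,\dd\nu_v$, once with range $R$ and once with range $R+1$. This gives $\sum_v\bE\int g_v^{R+1}g_v^R\,\dd\nu_v=h_R$, and hence
\[
\sum_v\bE\int(g_v^{R+1}-g_v^R)^2\,\dd\nu_v=h_{R+1}-h_R .
\]
For some $R\le R_0$ the right-hand side is at most $W/R_0$. For this $R$, the Cauchy--Schwarz inequality gives $e_R\le W/\sqrt{R_0}$. Since $g^R$ is also a rule of range $R_0$, the claim follows from \eqref{eq:eR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $g$ be a rule of range $R$, bounded with parameter $\Delta$. Then $\bE[\Dd_v(g)]$ is a function of $B_{R+1}(v)$. It is at most $C(1+d_v)$, with $C$ depending only on $\lambda$, $T$ and $\Delta$, because the gate term vanishes when $d_v>\Delta$. By (L) and Scheff\'e's lemma, the distributions of the balls, weighted by $1+d_v$, converge in total variation. Therefore
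\begin{equation}\label{eq:unif}
\sup_g\Big|\frac1N\bE[\Dd(g)]-\sE\,\bE[\Dd_o(g)]\Big|\to0,
\end{equation}
where the supremum is over the rules with given $R$ and $\Delta$. Together with Proposition~\ref{prop:dir}, this yields $\limsup u_T(V)/N\le\gamma_T$.

Conversely, take the rule provided by Proposition~\ref{prop:avg} for $G_N$, and replace it by $1$ on all balls that carry a label larger than $\Delta$. At a vertex where the rule is changed, the mean energy becomes at most $K_v+\lambda Td_v$. At any other vertex the energy does not increase, since the values at its neighbours can only rise. By \eqref{eq:unif} and (L),
\[
\gamma_T\le\liminf_{N\to\infty}\frac{u_T(V)}N+\frac{2\lambda T\,\sE[d_o]}{\sqrt{R_0}}+\sE\big[(K_o+\lambda Td_o)\,\one\{B_{R_0}(o)\text{ has a label}>\Delta\}\big].
\]
Let first $\Delta\to\infty$ and then $R_0\to\infty$.
\end{proof}

\section{Long-time estimates on connected graphs}\label{sec:conn}

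This section proves Theorem~\ref{thm:longC}. If the infection is given a long time to die, different parts of the graph may lose it at very different moments. We first show that no prescribed schedule is cheaper than the simultaneous one. We then show that few schedules need to be considered.

\subsection{A symmetrisation inequality}\label{sec:sym}

\begin{lemma}\label{lem:sub}
Let the edges of a finite acyclic directed graph be open independently, with probabilities in $(0,1)$. For vertex sets $A$ and $Y$, let $U(A,Y)\in[0,\infty]$ be minus the logarithm of the probability that no open path leads from $A$ to $Y$. Then
\begin{equation}\label{eq:sub}
U(A\cup A',Y\cap Y')+U(A\cap A',Y\cup Y')\le U(A,Y)+U(A',Y').
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction on the number of edges. If there are none, $U(A,Y)$ is $0$ for disjoint sets and $\infty$ otherwise, and \eqref{eq:sub} holds.

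Otherwise choose an edge from $x$ to $y$ such that no edge enters $x$. Let $\varrho$ be the probability that it is open, and let $\tilde U$ refer to the graph without it. Let $W\ge0$ be a random variable with $\PP(W>z)=\varrho\eee^{-z}/(1-\varrho+\varrho\eee^{-z})$ for $z\ge0$. Then $\EE[W\wedge a]=-\log(1-\varrho+\varrho\eee^{-a})$ for $a\in[0,\infty]$. The chosen edge can only be the first edge of a path, and $\tilde U$ is increasing in its first argument. Hence
\[
U(A,Y)=\EE\min_{S\supset A}\big[\tilde U(S,Y)+W\,\one\{x\in A,\ y\notin S\}\big].
\]
Given $W$, let $S$ and $S'$ be minimisers for $(A,Y)$ and $(A',Y')$. Use $S\cup S'$ and $S\cap S'$ for the two terms on the left of \eqref{eq:sub}. The sum of the two indicators does not increase. By the induction hypothesis, neither does the sum of the two values of $\tilde U$.
\end{proof}

The lemma carries over to connections between finitely many points of the graphical construction at times in $\ell\ZZ$, for any $\ell>0$. Indeed, cut time into intervals of length $h=\ell/j$. Open the edge from $(v,s)$ to $(v,s+h)$ if the interval contains no recovery mark at $v$. Open the edge from $(v,s)$ to $(y,s+h)$ if it contains an arrow from $v$ to $y$. The connection probabilities converge as $j\to\infty$. We may also let each starting point or end point count only with a given probability, by attaching an auxiliary edge to it. In particular, \eqref{eq:eta} gives
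\begin{equation}\label{eq:usub}
u_t(A\cup A')+u_t(A\cap A')\le u_t(A)+u_t(A').
\end{equation}

Now fix $\ell>0$, $q\in(0,1)$ and $V'\subset V$. We identify $(v,k)\in V'\times\ZZ$ with the space-time point $(v,k\ell)$, and declare each such point \emph{active} with probability $q$, independently of everything else. A \emph{profile} is a set $X\subset V'\times\ZZ$ that differs from the flat profile $X_0=V'\times\{k\le0\}$ in finitely many points. The active points in $X$ are \emph{sources}, and the other active points are \emph{sinks}. Set
\[
\Psi(X)=-\log\PP(\text{no path leads from a source to a sink}).
\]

\begin{proposition}\label{prop:flat}
For every profile $X$ we have $\Psi(X)\ge\Psi(X_0)$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:sub} to the points in a finite time window, and let the window grow. This gives
\begin{equation}\label{eq:Psub}
\Psi(X\cup X')+\Psi(X\cap X')\le\Psi(X)+\Psi(X').
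\end{equation}
The function $\Psi$ is invariant under translations in $k$. By duality, $\Psi(X^*)=\Psi(X)$, where $X^*=\{(v,k):(v,1-k)\notin X\}$.

Choose $n$ such that $X$ and $X^*$ agree with $X_0$ for $|k|\ge n$, and let $J>n$. Consider the $4J+2$ translates of $X$ and $X^*$ by $-J,\dots,J$. Let $h(v,k)$ be the number of these sets that contain $(v,k)$. Replacing two of the sets by their union and intersection leaves $h$ unchanged. Finitely many such replacements sort the family into the level sets of $h$. By \eqref{eq:Psub},
\begin{equation}\label{eq:sort}
(4J+2)\,\Psi(X)\ge\sum_{i=1}^{4J+2}\Psi(\{h\ge i\}).
\end{equation}

If $X$ or $X^*$ contains $(v,k+J+1)$, then it contains $(v,k-J)$. Hence $h$ is non-increasing in $k$. In the column above $v$, the net number of points that $X$ has in excess of $X_0$ is the opposite of the corresponding number for $X^*$. Therefore
\[
h(v,k)=2(J-k+1)\qquad\text{for all $v\in V'$ and }|k|\le J-n .
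\]
It follows that $\{h\ge i\}$ is a translate of $X_0$ whenever $2(n+1)<i\le2(2J-n+1)$. Since $\Psi\ge0$, the right-hand side of \eqref{eq:sort} is at least $4(J-n)\Psi(X_0)$. Let $J\to\infty$.
\end{proof}

\subsection{Notation and decomposition of the graph}

In the rest of this section $\lambda>\lambda_c$, the graph satisfies (C), and all constants depend only on $\lambda$, $p$ and $M$. We use three known facts. There is $c>0$ such that, for the process on any tree $\Gamma$ with $n\ge2$ vertices, all $t\ge0$ and all $A\subset\Gamma$,
\begin{align}
\PP_\Gamma(\tau\le t)&\le t\exp(-cn/\log^2n),\label{eq:SV1}\\
\PP\big(\xi^A_t\ne\emptyset,\ \xi_t^A\ne\xi^\Gamma_t\big)&\le\exp\big(-c\lfloor t/(n\log^3n)\rfloor\big).\label{eq:SV2}
\end{align}
The first bound is \cite[Theorem 1.2]{SV1}, combined with the inequality $\PP(\tau\le t)\le t/\EE[\tau]$ of \cite[Lemma 4.5]{MMVY}. The second is \cite[Proposition 2.7]{SV1}. The third fact is that the process on the half-line, started from its endpoint, survives with probability at least $c$; see Durrett and Griffeath~\cite{DG}. Consequently, on any tree the process started from $x$ infects any given vertex $y$ at some time with probability at least $c$.

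Fix an integer $b$ with $(b-1)(p-1)\ge3$. For a large integer $m$, set
\[
\ell=m^{2b+1},\qquad r=m^{-b-1}.
\]
A \emph{cell} is a subtree $\Gamma$ of $G$ with $m\le|\Gamma|\le m^b$. A path is \emph{internal} if it uses only vertices and edges of $\Gamma$. Let $Z_k(\Gamma)$ be the set of vertices reached at time $k\ell$ by internal paths from $\Gamma\times\{(k-1)\ell\}$. We call the pair $(\Gamma,k)$ \emph{bad} if the set reached at time $k\ell$ by internal paths from $\Gamma\times\{(k-2)\ell\}$ is empty or differs from $Z_k(\Gamma)$. For a contact process $\xi$ on $G$ and a pair $(\Gamma,k)$ that is not bad,
\begin{equation}\label{eq:persist}
Z_{k-1}(\Gamma)\subset\xi_{(k-1)\ell}\quad\Longrightarrow\quad\emptyset\ne Z_k(\Gamma)\subset\xi_{k\ell}.
\end{equation}

\begin{lemma}\label{lem:cell}
For large $m$, every cell $\Gamma$ and every $x\in\Gamma$, the following hold.
\begin{itemize}
\item[(i)] The pair $(\Gamma,k)$ is bad with probability at most $\exp(-m^{3/4})$.
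\item[(ii)] With probability at least $r$, the set reached at time $k\ell$ by internal paths from $(x,(k-1)\ell)$ is non-empty and equals $Z_k(\Gamma)$.
\item[(iii)] $\PP(x\in Z_k(\Gamma))\ge r$.
\end{itemize}
\end{lemma}

\begin{proof}
For $t=\ell$, the right-hand side of \eqref{eq:SV2} is at most $\eee^{-cm}$. By \eqref{eq:SV1}, the probability in (i) is therefore at most $2\ell\exp(-cm/\log^2m)+\eee^{-cm}$, which proves (i).

The process on $\Gamma$ started from all of $\Gamma$ survives for time $\ell$ with probability at least $1/2$. So there is a vertex $y$ from which it survives that long with probability at least $1/(2m^b)$. By first infecting $y$, the process started from $x$ survives for time $\ell$ with probability at least $c/(2m^b)$. Now (ii) follows from \eqref{eq:SV2}, and (iii) follows by duality.
\end{proof}

\begin{lemma}\label{lem:part}
If $m\ge2M$ and $N\ge2m^2$, there are vertex-disjoint cells that cover all but at most $N/m$ vertices.
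\end{lemma}

\begin{proof}
Take a rooted spanning tree. Choose a deepest vertex $v$ whose subtree of descendants has at least $m$ vertices, and remove this subtree. It has at most $md_v$ vertices. Repeat until fewer than $m$ vertices are left. Discard these, and discard the removed subtrees with $d_v>m^{b-1}$. The remaining subtrees are cells. By (C), the number of discarded vertices is at most $m+mMNm^{-(b-1)(p-1)}\le N/m$.
\end{proof}

\subsection{Reduction of the time scale}

The next proposition is the main step of the section.

\begin{proposition}\label{prop:scale}
There are constants $C$ and $t_0$ such that, if $t\ge t_0$, $m=\lceil\log^4t\rceil$ and $N\ge2m^2$, then
\[
F_t\ge F_{\sqrt t}-\frac{CN}{\log t}.
\]
\end{proposition}

\begin{proof}
Take the cells of Lemma~\ref{lem:part}, and let $V'$ be the union of their vertex sets. We use the notation of Section~\ref{sec:sym} and set
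\[
q=m^{-2b-3},\qquad n=\lceil t/\ell\rceil,\qquad j=\lceil N/\sqrt m\rceil,\qquad s_0=mN/r .
\]
Let $\xi=\xi^V$. For $k\ge1$, call $(\Gamma,k)$ \emph{occupied} if $\emptyset\ne Z_k(\Gamma)\subset\xi_{k\ell}$. All pairs with $k\le0$ are declared occupied. On $\{\tau\le t\}$ no pair with $k\ge n$ is occupied, so the union of the sets $\Gamma\times\{k\}$ over the occupied pairs is a profile. We call it the \emph{profile of $\xi$}.

\step{Step 1. There are few profiles.} Bad pairs occur independently for different cells and for different $k$ of equal parity. There are at most $Nt$ pairs with $1\le k\le n$. Let $\mathcal B$ be the event that at least $2j$ of them are bad. By Lemma~\ref{lem:cell}(i),
\begin{equation}\label{eq:B}
\PP(\mathcal B)\le2\,(\eee Nt/j)^j\exp(-jm^{3/4})\le2\exp(-Nm^{1/4}/2).
\end{equation}

Call $(\Gamma,k)$, $1\le k\le n$, a \emph{loss} if $(\Gamma,k-1)$ is occupied and $(\Gamma,k)$ is not. Call it a \emph{gain} in the opposite situation. By \eqref{eq:persist}, a loss with $k\ge2$ is bad. There are at most $N/m\le j$ cells, and each has no more gains than losses. Outside $\mathcal B$ there are thus at most $3j$ losses and at most $3j$ gains. Their positions determine the profile. Hence, on $\{\tau\le t\}\setminus\mathcal B$, the profile of $\xi$ lies in a deterministic family $\mathcal X$ with
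\begin{equation}\label{eq:count}
|\mathcal X|\le\Big(\frac{\eee Nt}{6j}\Big)^{6j}\le\exp\Big(\frac{CN}{\log t}\Big).
\end{equation}

\step{Step 2. The infection rarely leaves its profile.} Call $(\Gamma,k)$, $k\ge1$, \emph{stray} if it is not occupied but $\xi_{k\ell}$ meets $\Gamma$. This is decided by time $k\ell$. For each stray pair choose a vertex $x\in\xi_{k\ell}\cap\Gamma$. If the event of Lemma~\ref{lem:cell}(ii) occurs for $x$ and $k+1$, then $(\Gamma,k+1)$ is occupied.

Examine these trials in order of increasing $k$. The cells are disjoint, so each trial succeeds with conditional probability at least $r$ given the previous ones. On $\{\tau\le t\}\setminus\mathcal B$ every success is a gain, so there are at most $3j\le N$ successes. By Chernoff's bound,
\begin{equation}\label{eq:stray}
\PP\big(\tau\le t,\ \mathcal B^c,\ \text{at least $s_0$ stray pairs}\big)\le\PP\big(\mathrm{Bin}(s_0,r)\le N\big)\le\eee^{-mN/8}.
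\end{equation}

\step{Step 3. Insertion of sinks and sources.} Fix $X\in\mathcal X$. Let $\mathcal G_X$ be the event that $\tau\le t$, that the profile of $\xi$ is $X$, and that fewer than $s_0$ pairs are stray. We claim that
\begin{equation}\label{eq:GX}
\PP(\mathcal G_X)\le\eee^{4N/m}\big(\eee^{-\Psi(X)}+\eee^{-mN}\big).
\end{equation}

Sources and sinks now refer to the deterministic set $X$. On $\mathcal G_X$, at most $m^bs_0$ points of $(V'\times\ZZ)\setminus X$ are infected, and $(1-q)^{m^bs_0}\ge\eee^{-2N/m}$. Let $\mathcal G_X'$ be the event that $\mathcal G_X$ occurs and no sink is infected. Then
\[
\PP(\mathcal G_X')\ge\eee^{-2N/m}\,\PP(\mathcal G_X).
\]

Let $\hat\xi_k$ be the set of vertices $v$ such that a path leads from $(v,k\ell)$ to a sink. On $\mathcal G'_X$, the set $\hat\xi_k$ is disjoint from $\xi_{k\ell}$ for $k\ge0$, and hence it is empty for $k\le0$. Call $(\Gamma,k)$ \emph{visited} if $k\ge1$, $\Gamma\times\{k\}\subset X$ and $\hat\xi_k$ meets $\Gamma$. On $\mathcal G_X'$ every visited pair is occupied, so it satisfies $\hat\xi_k\cap Z_k(\Gamma)=\emptyset$.

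The set $\hat\xi_k$ is determined by the sinks and by the graphical construction after time $k\ell$. The sets $Z_k(\Gamma)$ are independent of these and of each other. Examine the visited pairs in order of decreasing $k$. By Lemma~\ref{lem:cell}(iii), the probability that $\mathcal G_X'$ occurs with at least $s_0$ visited pairs is at most $(1-r)^{s_0}\le\eee^{-mN}$.

On the rest of $\mathcal G_X'$, at most $m^bs_0$ points of $X$ are connected to a sink. The activity of the points of $X$ is independent of everything used so far. Therefore
\[
\eee^{-\Psi(X)}\ge\eee^{-2N/m}\big(\PP(\mathcal G'_X)-\eee^{-mN}\big),
\]
which proves \eqref{eq:GX}.

\step{Step 4. The flat profile.} Put $J=m^2/q$ and $\kappa=\sqrt{2C_0/m}$. We claim that
\begin{equation}\label{eq:hard}
\eee^{-\Psi(X_0)}\le4\,\eee^{2\kappa N}\exp(-F_{2J\ell+2}).
\end{equation}
For $s\ge0$, let $\zeta_s$ be the set reached at time $s$ from the sources of $X_0$. This is a contact process with a random initial state. Since $|V\setminus V'|\le N/m$,
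\[
\eee^{-\Psi(X_0)}=\EE\Big[(1-q)^{\sum_{k\ge1}|\zeta_{k\ell}\cap V'|}\Big]
\le\eee^{-mN}+\PP\big(|\zeta_{k\ell}|\le2N/m\text{ for some }1\le k\le J\big).
\]
By \eqref{eq:kill}, \eqref{eq:K} and the strong Markov property, each of the two terms is at most $\eee^{\kappa N}\PP(\zeta_{J\ell+1}=\emptyset)$.

The event $\{\zeta_{J\ell+1}=\emptyset\}$ says that the backward process started from $V\times\{J\ell+1\}$ meets no source. Apply the same argument to this process at the times $0,-\ell,\dots,-(J-1)\ell$. It gives $\PP(\zeta_{J\ell+1}=\emptyset)\le2\eee^{\kappa N}\exp(-F_{2J\ell+2})$, and \eqref{eq:hard} follows.

\step{Conclusion.} For large $t$ we have $2J\ell+2=2m^{4b+6}+2\le\sqrt t$. Combining \eqref{eq:B}--\eqref{eq:hard} with Proposition~\ref{prop:flat}, we obtain
\[
\eee^{-F_t}\le2\eee^{-Nm^{1/4}/2}+\eee^{-mN/8}+\eee^{CN/\log t+4N/m}\big(4\,\eee^{2\kappa N}\eee^{-F_{\sqrt t}}+\eee^{-mN}\big).
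\]
For large $t$, each of $\eee^{-Nm^{1/4}/2}$, $\eee^{-mN/8}$ and $\eee^{-mN}$ is at most $\eee^{-C_0N}\le\eee^{-F_{\sqrt t}}$. Since $\kappa$, $1/m$ and $1/N$ are all $O(1/\log t)$, the proposition follows.
\end{proof}

\subsection{From polynomial to exponential times}

It remains to start the induction at a time by which the whole graph has equilibrated.

\begin{lemma}\label{lem:top}
For large $N$, all $t\ge N^{4b+7}$ and all $s\ge0$, we have $\PP_V(\tau\le s)\le(1+2s)\,\eee^{-F_t}$.
\end{lemma}

\begin{proof}
Take $m=N$, use a spanning tree as the only cell, and put $n=N^{b+2}$. Let $A\ne\emptyset$. By Lemma~\ref{lem:cell}(i), (ii) and \eqref{eq:persist}, with probability at least $r-n\exp(-N^{3/4})$ we have $Z_k\subset\xi^A_{k\ell}$ for all $1\le k\le n$.

Suppose that this holds and that $v\in\xi^V_{n\ell}\setminus\xi^A_{n\ell}$. Then the backward process from $(v,n\ell)$ is non-empty and misses $Z_k$ at each time $k\ell$, $1\le k\le n$. By Lemma~\ref{lem:cell}(iii), the latter event has probability at most $(1-r)^n\le\eee^{-N}$. A union bound over $v$ gives $\PP(\xi^A_{n\ell}=\xi^V_{n\ell})\ge r/2$.

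Repeat this over $N^{b+3}$ consecutive periods of length $n\ell$. By the Markov property and monotonicity, for every $A$,
\begin{equation}\label{eq:couple}
\PP\big(\xi^A_{t-1}\ne\emptyset,\ \xi^A_{t-1}\ne\xi^V_{t-1}\big)\le\eee^{-N^2/2}\le\eee^{-F_t}.
\end{equation}

Now let $i\ge1$, and let $\xi'$ be the process restarted from $V$ at time $i$. Suppose that $t+i-1<\tau\le t+i$. Then either $\xi'$ is extinct at time $t+i$, or at time $t+i-1$ the set $\xi^V$ is non-empty and differs from $\xi'$. By \eqref{eq:couple}, this has probability at most $2\eee^{-F_t}$. Sum over $i\le s$ and add $\PP_V(\tau\le t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:longC}]
If $T\ge N^{4b+7}$, then \eqref{eq:longC} follows from Lemma~\ref{lem:top}. Otherwise let $t=T^{2^i}$, with $i$ minimal such that $t\ge N^{4b+7}$. Then $t\le N^{8b+14}$. For large $N$, Proposition~\ref{prop:scale} therefore applies at each of the times $T^2,T^4,\dots,t$. It gives
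\[
F_t\ge F_T-\sum_{k\ge1}\frac{CN}{2^k\log T}=F_T-\frac{CN}{\log T},
\]
and Lemma~\ref{lem:top} yields \eqref{eq:longC}.

For the last claim, take the cells of Lemma~\ref{lem:part} with $m=\lceil\log^4T\rceil$. If $\tau\le T$, then the independent internal processes of all cells die by time $T$. By \eqref{eq:SV1},
\[
F_T\ge\sum_\Gamma\Big(\frac{c\,|\Gamma|}{\log^2|\Gamma|}-\log T\Big)\ge\frac{cN}{2b^2\log^2m}-\frac{N\log T}m .
\]
For large $T$ this is at least a constant times $N/(\log\log T)^2$.
\end{proof}

\section{Long-time estimates on expanders}\label{sec:exp}

For $\lambda\le\lambda_c$ a cell need not sustain the infection, and the argument of Section~\ref{sec:conn} is not available. Under (L) and (E) we construct instead a super-harmonic function of the kind used in \cite[Section 4]{BMP}, with a time average of $u_t$ in place of the Curie--Weiss free energy.

\subsection{A super-harmonic function}

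For $v\notin A$, set
\[
\pi_v=\pi_v(t,A)=1-\eee^{-\nabla_vu_t(A)}=\PP(v\in\eta_t\mid\eta_t\cap A=\emptyset),
\]
where the last equality is \eqref{eq:eta}. Let $\partial A$ be the set of vertices outside $A$ that have a neighbour in $A$. Expansion enters only through the following lemma, whose proof is given in Section~\ref{sec:tech}.

\begin{lemma}\label{lem:bdry}
For every $\eps>0$ there is $c>0$ such that the following holds for large $N$ and all $t\ge1$. If $K(A)\ge\eps N$ and $u_t(V)-u_t(A)\ge\eps N$, then $\sum_{v\in\partial A}\pi_v^2\ge cN$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:longE}]
Let $\eps\in(0,1)$, $\theta=1-\eps$ and $T\ge1$. Define
\[
\bar u=\frac1T\int_T^{2T}u_t\,\dd t,\qquad\psi=\eee^{-\theta\bar u},\qquad\Hh(u)=\eee^{u}\Ll\eee^{-u}.
\]
For each $A$, the map $u\mapsto\Hh(u)(A)$ is convex, and $\Hh(u_t)=-\partial_tu_t$. In $\Hh(\theta u_t)$, we bound the recovery terms using $z^\theta-1\le\theta(z-1)$. We bound the infection terms using $(1-\pi)^\theta-1\le-\theta\pi-\theta\eps\pi^2/2$. This gives
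\[
\Hh(\theta u_t)(A)\le-\theta\,\partial_tu_t(A)-\frac{\lambda\theta\eps}2\sum_{v\in\partial A}\pi_v(t,A)^2 .
\]
Average over $t$, and use convexity and $0\le u_t\le C_0N$. We obtain
\begin{equation}\label{eq:drift}
\frac{\Ll\psi(A)}{\psi(A)}\le\frac{C_0N}T-\frac{\lambda\theta\eps}{2T}\int_T^{2T}\sum_{v\in\partial A}\pi_v(t,A)^2\,\dd t .
\end{equation}

Suppose first that $\eps N\le\bar u(A)\le\bar u(V)-2\eps N$. Then $K(A)\ge\eps N$ by \eqref{eq:grad}. Moreover, $u_t(V)-u_t(A)\ge\eps N$ for a fraction at least $\eps/C_0$ of the times $t\in[T,2T]$. By Lemma~\ref{lem:bdry}, the subtracted term in \eqref{eq:drift} is at least $c'N$, where $c'>0$ does not depend on $T$. We fix $T\ge C_0/c'$. Then $\Ll\psi(A)\le0$ for all such $A$.

If instead $\bar u(A)>\bar u(V)-2\eps N$, then \eqref{eq:drift} gives $\Ll\psi(A)\le C_0N\eee^{2\eps N}\psi(V)$.

Let $\sigma$ be the first time at which $\bar u(\xi_t)<\eps N$. Then $\sigma\le\tau$ and $\psi(\xi_\sigma)\ge\eee^{-\eps N}$. By Dynkin's formula,
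\[
\eee^{-\eps N}\,\PP_V(\tau\le s)\le\EE_V[\psi(\xi_{s\wedge\sigma})]\le(1+C_0Ns)\,\eee^{2\eps N}\psi(V).
\]
By \eqref{eq:sandwich} and \eqref{eq:K}, $\theta\bar u(V)\ge F_{2T+1}-\eps C_0N$. For large $N$ this proves \eqref{eq:longE}, with $2T+1$ in place of $T$ and $(C_0+4)\eps$ in place of $\eps$.
\end{proof}

\subsection{Two technical lemmas}\label{sec:tech}

Lemma~\ref{lem:bdry} relies on a Harnack inequality, which we prove by a local modification of the graphical construction.

\begin{lemma}\label{lem:harnack}
Let $t\ge1$, and let $x,y\notin A$ be neighbours with degrees at most $\Delta$. Then
\[
\pi_y\ge\frac{\lambda}{32(1+\lambda)\Delta}\,\pi_x^2 .
\]
\end{lemma}

\begin{proof}
Put $s=\pi_x/(8(1+\lambda)\Delta)$ and $\mathcal A=\{\eta_t\cap A=\emptyset\}$. Call \emph{special} the arrows in $[0,s]$ that start or end at $x$ or $y$, and the recovery marks at $y$ in $[0,s]$. Let $\mathcal E_0$ be the event that there is no special arrow. Let $\mathcal E_1$ be the event that there is exactly one special arrow, that it goes from $y$ to $x$, and that there is no special recovery mark. Then $\PP(\mathcal E_1)=\lambda s\eee^{-s}\PP(\mathcal E_0)$. By Harris' inequality,
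\[
\PP(\mathcal E_0^c\mid\mathcal A)\le\PP(\mathcal E_0^c)\le4\lambda\Delta s\le\pi_x/2 .
\]

Let $\mathcal G$ be the event that $\mathcal A\cap\{x\in\eta_t\}$ holds after all special arrows and marks are deleted. It is independent of $\mathcal E_0$ and $\mathcal E_1$. On $\mathcal E_0$ it coincides with $\mathcal A\cap\{x\in\eta_t\}$, because no path from $(A\cup\{x\})\times\{0\}$ visits $y$ during $[0,s]$. Hence $\PP(\mathcal E_0\cap\mathcal G)\ge\pi_x\PP(\mathcal A)/2$.

On $\mathcal E_1\cap\mathcal G$, no path from $A\times\{0\}$ visits $x$ or $y$ during $[0,s]$, so $\mathcal A$ holds. The path from $(x,0)$ to $Q\times\{t\}$ stays at $x$ during $[0,s]$, and the special arrow joins $(y,0)$ to it. So $y\in\eta_t$. Therefore
\[
\pi_y\,\PP(\mathcal A)\ge\PP(\mathcal E_1\cap\mathcal G)=\lambda s\eee^{-s}\,\PP(\mathcal E_0\cap\mathcal G)\ge\tfrac14\lambda s\,\pi_x\,\PP(\mathcal A).\qedhere
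\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bdry}]
By \eqref{eq:usub}, $\sum_{v\notin A}\nabla_vu_t(A)\ge u_t(V)-u_t(A)\ge\eps N$. Let $S$ be the set of $v\notin A$ with $\nabla_vu_t(A)\ge\eps/2$. Then $K(S)\ge\eps N/2$ by \eqref{eq:grad}. By \eqref{eq:K}, both $S$ and $A$ have at least $3\delta N$ vertices, where $\delta=\eps^2/(12C_0)$.

Take $R$ from (E). Fewer than $\delta N$ vertices are at distance more than $R$ from $A$. By (L), there is $\Delta\ge2$ such that, for large $N$, at most $\delta N$ balls of radius $R$ carry a label larger than $\Delta$. Hence at least $\delta N$ vertices $x\in S$ are joined to $A$ by a shortest path of length at most $R$ on which all degrees are at most $\Delta$.

Let $y\in\partial A$ be the last vertex of such a path outside $A$. We have $\pi_x\ge1-\eee^{-\eps/2}$. Applying Lemma~\ref{lem:harnack} along the path gives $\pi_y\ge\pi_*$, where $\pi_*>0$ depends only on $\eps,\lambda,R,\Delta$. Each $y$ arises from at most $\Delta^R$ vertices $x$. Thus the claim holds with $c=\delta\pi_*^2\Delta^{-R}$.
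\end{proof}

\section{Examples and a counterexample}\label{sec:ex}

\subsection{Random graphs}

Suppose that the graphs are random and that (L) holds in probability, with a deterministic limit law. Passing to almost surely convergent subsequences, we see that Theorem~\ref{thm:fixed} holds in probability. The same is true of Theorem~\ref{thm:exp}, provided that for each $\delta$ the property in (E) holds for some $R$ with probability tending to one. Since Theorem~\ref{thm:longC} is uniform over the graphs satisfying (C), Theorem~\ref{thm:conn} holds in probability if the graphs are connected and $N^{-1}\sum_vd_v^p$ is tight. In this case the convergence of the average degree follows from that of the balls.

\begin{proof}[Proof of Corollary~\ref{cor:ex}]
(a) The graph is connected and has $n+2$ vertices. Local convergence in probability is proved by Stufler~\cite{Stu}. For the degrees we use Tutte's results~\cite{Tut}. The vertices of the quadrangulation correspond, with their degrees, to the vertices and faces of a uniform rooted map with $n$ edges. The number $a_n$ of such maps satisfies $a_{n+1}/a_n=6(2n+1)/(n+3)<12$.

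A map whose root face has degree $k$ yields $k+1$ maps with $n+1$ edges by drawing a new root edge across that face, and no map arises twice. So the mean degree of the root face is less than $12$. The root is uniform among the $2n$ corners, and the law of the map is self-dual. Hence $\sum_vd_v^2$ has mean at most $48n$, and Theorem~\ref{thm:conn} applies.

(b) The graph is connected because the square is. Almost surely, for large $n$, its vertex set contains all points in $[-n,n]^2$ and is contained in $[-n-\sqrt n,n+\sqrt n]^2$. The degree of the typical point has finite moments of all orders; see Zuyev~\cite{Zuy}. The ergodic theorem now gives (L) and (C) almost surely, the limit being the Palm version of the triangulation.

(c) Local convergence in probability and large-set expansion are established in \cite{BBCS,ABS}. With $k$ edges per new vertex, the average degree tends to $2k$, which is the mean of the limiting degree law. So (L) holds. Large-set expansion means that, for each $\delta$, there is $\alpha>0$ such that with high probability every set of between $\delta N$ and $N/2$ vertices has at least $\alpha N$ boundary edges. By (L) the degrees are uniformly integrable, so such a set $A$ has $|\partial A|\ge\alpha'N$ for some $\alpha'>0$. Thus the $\lceil1/\alpha'\rceil$-neighbourhood of any set of at least $\delta N$ vertices has more than $N/2$ vertices. This gives (E), and Theorem~\ref{thm:exp} applies.
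\end{proof}

\subsection{Failure of locality below the one-dimensional threshold}

\begin{proof}[Proof of Proposition~\ref{prop:fail}]
Choose an even $d$ so large that $\lambda$ exceeds the survival threshold of the $d$-regular tree. Typical random $d$-regular graphs are expanders and converge locally to this tree. By \cite{MV,LS}, the process survives on them for an exponentially long time. We may thus fix a deterministic sequence $H_n$ with these properties, where $H_n$ has $n$ vertices. By Theorem~\ref{thm:exp} it has a rate $\gamma$, and $\gamma>0$.

Let $\Lambda$ be a large integer. Let $G$ consist of two copies of $H_n$ joined by a path with $\Lambda n$ vertices, which we call the corridor. Let $G'$ consist of $H_{2n}$ with a pendant path of $\Lambda n$ vertices. Both graphs have $N=(2+\Lambda)n$ vertices, and they have the same local limit. By monotonicity, $\tau\ge\eee^{7\gamma n/4}$ on $G'$ with probability tending to one.

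Let $G^1$ and $G^2$ be the two subgraphs of $G$ formed by the corridor and one copy of $H_n$. Forbid the arrows on the attaching edge, and apply Harris' inequality in the corridor. This gives
\[
F_T(G^i)\le F_T(H_n)+2\lambda T-\Lambda n\log\PP^{\ZZ}_{\{0\}}(\tau\le T),
\]
where the last probability refers to the process on $\ZZ$ and tends to $1$ as $T\to\infty$. By Theorem~\ref{thm:fixed}, \eqref{eq:sandwich} and \eqref{eq:upper}, the mean extinction time on $G^i$ is at most $\eee^{5\gamma n/4}$ for large $n$. So, with probability tending to one, the processes on $G^1$ and $G^2$ are both extinct at time $s=\eee^{3\gamma n/2}$.

A path of the graphical construction that stays in neither $G^1$ nor $G^2$ must cross the whole corridor. For $\lambda<\lambda_c$, the process on $\ZZ$ started from one site reaches distance $k$ with probability at most $C\eee^{-ck}$; see \cite[Part I, Section 2]{Lig}. A crossing therefore starts before time $s$ with probability at most $2\lambda sC\eee^{-c(\Lambda n-1)}$. This tends to $0$ if $c\Lambda>2\gamma$. Hence $\tau\le\eee^{3\gamma n/2}$ on $G$ with probability tending to one.
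\end{proof}

\end{document}
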